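\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\begin{document}
\title{Reconstruction of a multidimensional scenery at the recurrence
threshold of a branching random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an i.i.d.\ scenery on $\Z^d$, $d\ge2$, seen along a branching
random walk, and determine how much branching is needed to reconstruct it.
Suppose that particles split at a time-dependent rate, that the mean
population at time $n$ is $m_n$, and that $\log m_n/\log n$ has a limit.
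Then the scenery can be reconstructed a.s.\ if and only if
$\sum m_nn^{-d/2}=\infty$. In particular $n^{d/2-1}$ particles are enough.
A critical branching random walk conditioned to survive reconstructs the
scenery if and only if $d\le4$. Two colors suffice, the genealogy need not
be observed, and the colors may be reported with errors. This improves on
\cite{MPP}, which uses exponentially many particles and at least $2d+1$
colors.
\end{abstract}

\section{Introduction}
A \emph{scenery} is a coloring $\xi$ of $\Z^d$ with $\kappa$ colors. A
particle performs a random walk $S$, and an observer who cannot see it is
told the colors $\xi(S_0),\xi(S_1),\ldots$. The \emph{scenery reconstruction
problem} asks whether this record determines $\xi$ up to a symmetry of the
lattice. The problem is harder when there are fewer colors, and when the
walk comes back less often.

Some sceneries cannot be reconstructed \cite{Lind}, so one studies random
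ones. On $\Z$, Matzinger \cite{M} reconstructed an i.i.d.\ scenery with two
colors, and Matzinger and Rolles \cite{MR} showed that reconstruction can
survive a small rate of errors. On $\Z^2$, L\"owe and Matzinger \cite{LM}
succeeded with a very large number of colors. For $d\ge3$ a single walk
misses most sites. Popov and Pachon \cite{PP} therefore used a branching
random walk, whose particles see a window around their position. Matzinger,
Pachon and Popov \cite{MPP} removed the windows, for $\kappa\ge2d+1$ equally
likely colors.

In \cite{PP} and \cite{MPP} the population grows exponentially. Every short
path near the origin is then soon followed by some particle, and
reconstruction becomes a combinatorial problem. Yet branching was brought in
to make the process recurrent, and recurrence needs only about $n^{d/2-1}$
particles at time $n$. It is natural to ask whether reconstruction needs
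more. For ordinary random walks, the question whether recurrence is enough
is Question~7 in the survey \cite{dHS}.

In the present article we show that the two thresholds coincide, both for
slowly branching walks with regular growth and for critical branching random
walks. The latter are recurrent exactly when $d\le4$; see \cite{BC} for
geometric offspring, and also \cite{LGL}. At the threshold, the mean number
of visits to the origin may diverge as slowly as $\log\log n$, or more slowly
still. For $d\ge3$ each line of descent is transient, so the rare particles
which visit the origin have to be picked out from the whole population by
their colors alone.

A related problem is to \emph{distinguish} two given sceneries, which
Benjamini and Kesten \cite{BK} did for almost all pairs in dimensions one
and two. Both problems are tied to the $T,T^{-1}$-transformation of ergodic
theory \cite{Kal}; see \cite{dHS} for this history. Recently Nguyen
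\cite{Ng} found the number of colors needed to reconstruct an arbitrary
unknown finite graph. The obstruction there is an orthogonal change of basis
which preserves the probabilities of all words. One of our tasks is to
exclude such changes of basis on $\Z^d$.

\section{Model and Statement of Results}
Throughout, $d\ge2$. The colors $\xi(z)$, $z\in\Z^d$, are i.i.d.\ with values
in $\{0,\ldots,\kappa-1\}$. We assume only that the colors $0$ and $1$ have
positive probability. Two sceneries are \emph{equivalent}, written
$\xi\sim\xi'$, if $\xi'\circ\varphi=\xi$ for an isometry $\varphi$ of $\Z^d$.

The particles form a rooted random tree with generations $G_n$. Put
$Z_n=|G_n|$ and $m_n=\E Z_n$. We consider two models.
\begin{itemize}
\item[(A)] Given numbers $b_n\in[0,1]$, each particle of $G_n$ independently
has two children with probability $b_n$, and one child otherwise. Thus
$m_n=\prod_{k<n}(1+b_k)$. The model of \cite{MPP} is $b_n=b>0$.
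\item[(B)] The tree is a critical Galton--Watson tree conditioned to survive
\cite{Kes}, whose offspring law has variance $\sigma^2>0$ and a finite third
moment. That is, each generation has one \emph{spine} particle with a
size-biased number of children, one of which continues the spine, and the
other particles reproduce by the offspring law. Thus $m_n=1+\sigma^2n$.
\end{itemize}
The root is at the origin, and each child is placed at a uniformly chosen
neighbor of the position of its parent. Fix $\varepsilon\in[0,1)$. With
probability $1-\varepsilon$ a particle \emph{reports} the color of its
position, and otherwise it reports a uniformly chosen color. The scenery, the
tree, the steps and the errors are independent.

The \emph{record} of a particle is the sequence of reports along its line of
descent. The \emph{observations} $\chi$ consist, for each $n$, of the
unordered list of the records of $G_n$. Neither positions nor family
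relations are given. A \emph{reconstruction algorithm} is a measurable map
$\Lambda$ from observations to sceneries. It may depend on the parameters of
the model.

\begin{theorem}\label{thmA}
Consider model (A).
\begin{itemize}
\item[(i)] If $\sum_nm_nn^{-d/2}=\infty$ and $m_n\ge n^{d/2-1-o(1)}$, there
is an algorithm with $\Prob(\Lambda(\chi)\sim\xi)=1$.
\item[(ii)] If $\sum_nm_nn^{-d/2}<\infty$, every algorithm has
$\Prob(\Lambda(\chi)\sim\xi)=0$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thmB}
Consider model (B). If $d\le4$, there is an algorithm with
$\Prob(\Lambda(\chi)\sim\xi)=1$. If $d\ge5$, every algorithm has
$\Prob(\Lambda(\chi)\sim\xi)=0$.
\end{theorem}

If $\log m_n/\log n$ converges in $[0,\infty]$, the growth condition in (i)
follows from the divergence of the series, so the series alone decides. For
example, if $b_n=\beta/n$ for large $n$, reconstruction is possible exactly
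when $\beta\ge d/2-1$. If $d\ge3$ and $m_n\asymp n^{d/2-1}(\log n)^{-\gamma}$,
it is possible exactly when $\gamma\le1$. For $d=2$ both conditions always
hold, even without any branching. We do not know whether the growth condition
can be dropped for irregular sequences $(b_n)$ when $d\ge3$.

\subsection{Main Ideas}
The method of \cite{MPP} rests on short words which can be read at only one
place. With two colors there are far more paths than words, and that method
is not available. We replace a word by a set of words, called a
\emph{label}, and we ask where it is \emph{likely} to be read.

We write $|x|$ for the $\ell^1$ norm, $B(x,r)$ for its balls and
$B(r)=B(0,r)$. A site is \emph{even} if $|x|$ is. Let $P$ be the transition
operator of simple random walk and $p_t(x)=P^t(0,x)$. We use the standard
Gaussian estimates and the local central limit theorem \cite[Chapter~2]{LL}.
In particular
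\begin{equation}\label{heat}
p_t(x)\le C(1+t+|x|^2)^{-d/2}.
\end{equation}
If $x$ has the parity of $t\to\infty$, then $p_t(x)\asymp t^{-d/2}$ for
$|x|=O(\sqrt t)$, and $p_t(x)/\bar p_t\to1$ for $|x|=o(\sqrt t)$, where
$\bar p_t=2(d/2\pi t)^{d/2}$. In $t\ge2$ steps, the mean number of visits to
any site is at most $C\log t$.

For a set $A$ of words, $Q_x(A)$ is the probability, given $\xi$, that a
simple random walk from $x$, with errors as above, reports a word of $A$. For
fixed $A$ put $\bar Q(A)=\E Q_0(A)$. Let $D_c$ be multiplication by
$\one\{\xi=c\}$. A \emph{monomial} is a finite, possibly empty, product $T$
of the operators $P,D_0,\ldots,D_{\kappa-1}$. For a second scenery $\xi'$ we
write $T'$ for the same product formed with $\xi'$. A function is
\emph{rapidly decreasing} if it is $O(|z|^{-k})$ for every $k$. A random
variable is \emph{observable} if it is a.s.\ equal to a measurable function
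of $\chi$.

\subsection{The algorithm $\Lambda$}
The algorithm has four phases.
\begin{enumerate}
\item \textbf{First phase: Construction of the labels.} At scale $n$ we
define labels which a typical site produces with probability at most
$n^{-M}$, where $M=100d$. A fraction $n^{-1/M}$ of the sites, the
\emph{beacons}, produce some label with probability at least $n^{-1/M}$.
\item \textbf{Second phase: Recognizing the origin.} The labels read most
often in generations $n$ to $2n$ form a dictionary. A walk started at the
origin has a fair chance of reading many of them, and a walk started far
away almost never does. We apply this test, at all scales, to the record of
a particle read backwards.
\item \textbf{Third phase: Averaging over the returns.} We count the words
which follow a successful test. This gives the exact law of the record of a
walk whose starting point has a rapidly decreasing distribution.
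\item \textbf{Fourth phase: Finding the scenery.} We output a scenery which
is consistent with that law. The beacons force it to be equivalent to $\xi$.
\end{enumerate}
The first three phases give the following result.

\begin{theorem}\label{thmC}
Under the assumptions of Theorem \ref{thmA}(i), or in model (B) with $d\le4$,
there is a random function $h:\Z^d\to[0,\infty)$, a.s.\ nonzero and rapidly
decreasing, such that $\langle\one,Th\rangle$ and $\langle h,Th\rangle$ are
observable for every monomial $T$.
\end{theorem}

The fourth phase rests on a uniqueness theorem in which nothing is assumed
about the competing scenery.

\begin{theorem}\label{thmD}
Almost every $\xi$ has the following property. Let $h\ge0$ be nonzero and
rapidly decreasing, let $\xi'$ be any scenery, and let $h'\ge0$ be summable.
If $\langle\one,Th\rangle=\langle\one,T'h'\rangle$ and
$\langle h,Th\rangle=\langle h',T'h'\rangle$ for every monomial $T$, then
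$\xi\sim\xi'$.
\end{theorem}

\subsubsection{The address trick}
Call $-\log\Prob(E)$ the cost of an event $E$. To build labels we need an
event on which the record carries much more information about the scenery
than the event costs. We plant $N$ different addresses in the scenery, at a
cost of $O(\log N)$ each. The colors which follow the reading of an address
are a sample from its surroundings. From polynomially many samples we can
estimate $K$ weighted averages of those surroundings, for any fixed $K$. Each
average carries $c\log N$ bits, and these bits cost nothing because the
surroundings were not planted. Now $N$ walks from a common point supply
enough samples for nearly all the addresses, and making one walker return $N$
times costs $O(N\log N)$. The ratio of information to cost is therefore of
order $K$.

\subsubsection{Traps and focusing}
For the fourth phase, a label read without errors must identify one exact
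site.

\begin{example}
Consider the pattern
\[
\begin{array}{ccccccc}
 & & &0& & & \\
 & &0&1&0& & \\
 &0&1&0&1&0& \\
\mathbf{1}&1&0&0&0&1&0\\
 &0&1&0&1&0& \\
 & &0&1&0& & \\
 & & &0& & &
\end{array}
\]
A walk which reads $1,1,0$ and is then in the inner diamond of zeros must
have started at the bold site. If the diamond is large, a long run of zeros
is very unlikely to be read anywhere else nearby.
\end{example}

Beacons thus act as point sources at a sparse set of sites. The data
determine the effect of any function of $P$ on these sources, including the
unitary group $e^{\ii tP}$. We superpose waves sent from the beacons so that
they focus on a single site, and read its color. Unitarity keeps the errors
from growing.

Several ideas are borrowed. Labels play the role of the short words of
\cite{MPP} and of the fingerprints of \cite{LeM}. Locating a walker first and
averaging afterwards is the scheme of \cite{M,LM}, and of \cite{PZ} in trace
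reconstruction. The unitary map in Section \ref{s4} comes from the
Gelfand--Naimark--Segal construction, and the focusing is a lattice version
of the time-reversal mirror of acoustics \cite{Fink}.

\section{Proof of Theorem \ref{thmC}}
\subsection{First phase}
Recall that $M=100d$. Suppose we are given an integer $\ell$ and a finite
family $\mathcal A_n$ of pairwise disjoint sets of words of length $\ell+1$,
called \emph{labels}. Let $A_x$ be the label which maximizes $Q_x(A)$, with
ties broken by a fixed order. Call $x$ an \emph{$n$-beacon} if
$Q_x(A_x)\ge n^{-1/M}$ and, in the case $\varepsilon=0$, also
\[
Q_y(A_x)\le n^{-M}\quad\text{whenever }0<|y-x|\le2\ell.
\]
The label $A_x$ depends only on the scenery in $B(x,\ell)$. Whether $x$ is a
beacon depends only on the scenery in $B(x,3\ell)$.

\begin{lemma}[The first phase works]\label{beacon}
For all large $n$ one can choose $\ell\le(\log n)^6$ and $\mathcal A_n$ so
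that $\bar Q(A)\le n^{-M}$ for every label $A$, and
\[
\Prob(0\text{ is an $n$-beacon})\ge n^{-1/M}.
\]
\end{lemma}

\begin{proof}
Let $K$ be an integer, chosen at the end, and let $N$ be large. The constants
$c,C$ do not depend on $K$, although the meaning of ``large'' may. Put
\[
J=\lfloor N^{1/(8d^2)}\rfloor,\quad L=4J^2,\quad R=\lceil N^{1/d}\rceil L,
\quad j_s=\lfloor J^{1+s/K}\rfloor\quad(1\le s\le K).
\]
Note that $R\le N$. Let $\zeta=\one\{\xi=1\}$. If a walk reports the color
$c$, we call $(\one\{c=1\}-\varepsilon/\kappa)/(1-\varepsilon)$ its
\emph{corrected report}. This is bounded, and its mean over the errors is the
value of $\zeta$ at the current position.

\emph{Step 1: addresses.} Let $q$ and $u$ be integers. To write a digit
$a\in\{0,\ldots,q-1\}$ in a cube $x+[-u,u]^d$, give color $1$ to the sites
whose first coordinate modulo $q$ lies in $\{0,\ldots,a-1\}$, and color $0$
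to the others. To write an \emph{address} $(a_0,\ldots,a_{k_0-1})$ at $z$,
write $a_k$ in the cube with center $z+3kue_1$.

Put $\ell_0=2k_0u^2$. A word of length $\ell_0$ \emph{spells} an address as
follows. Average the corrected reports at the times
$2ku^2\le t<(2k+1)u^2$, multiply by $q$, and take the nearest digit as the
$k$-th digit.

By Donsker's theorem there is $c_0=c_0(d)\in(0,1/2)$ with the following
property for large $u$. A walk started within $u/2$ of the center of a cube
has probability at least $2c_0$ of staying in the cube for $u^2$ steps and
being within $u/2$ of the next center after $2u^2$ steps. By the law of large
numbers for the first coordinate modulo $q$, the probability of staying in
the cube and misreading the digit tends to $0$ as $u\to\infty$. So for
$u\ge u(q)$, a walk from $z$ spells the address written there with
probability at least $c_0^{k_0}$.

Take $k_0=\lfloor\log N/(4d\log(1/c_0))\rfloor$. Fix $q$ so large that
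$q^{k_0}\ge N^4$ for large $N$, and then fix $u$ large. Now
$c_0^{k_0}\ge N^{-1/(4d)}$ and $\ell_0\asymp\log N$, and an address written at
$z$ lies in $B(z,\ell_0)$.

\emph{Step 2: the planted pattern.} Choose sites
$z_1,\ldots,z_N\in4L\Z^d$, all distinct, with $R\le|z_i|\le CR$. The
\emph{cells} $B(z_i,L)$ are disjoint. Write an address at each $z_i$. For the
moment these addresses are independent and uniform.

We also plant a \emph{trap}, which is disjoint from the cells. Put
$r=\lfloor N^{1/(2d)}\rfloor$ and $o=(r+2)e_1$. The origin and the sites at
distance $r+1$ from $o$ get color $1$, and the rest of $B(o,r+2)$ gets color
$0$.

All remaining sites are \emph{free} and keep their i.i.d.\ colors. Write
$\Prob^*$ for the resulting law. The pattern occupies at most $CN\log N$
sites. So for any fixed addresses, it occurs in the original scenery with
probability at least $N^{-CN}$.

\emph{Step 3: tours.} A \emph{tour} is a walk of $R^2$ steps from the origin,
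cut into blocks of $L$ steps. Consider the blocks whose first $\ell_0$ reports
spell the $i$-th address, and add up their corrected reports at time
$\ell_0+j_s$ of the block. Let $Y_{i,s}$ be the average of this sum over $N$
independent tours.

Call a block \emph{near} if it starts in $B(z_i,2\ell_0)$. Given the scenery,
the near blocks contribute to $Y_{i,s}$ the mean
\[
y_{i,s}=\sum_x(\nu_iP^{j_s})(x)\,\zeta(x).
\]
Here $\nu_i(x)$ is the expected number of near blocks of one tour which spell
the $i$-th address and are at $x$ after $\ell_0$ steps. The measure $\nu_i$
lives on the even sites of $B(z_i,3\ell_0)$ and depends only on the scenery
in that ball. Hence $y_{i,s}$ depends only on the $i$-th cell.

Put $\gamma=R^{2-d}/L$. The expected number of blocks starting at a given site
of $B(z_i,2\ell_0)$ is at most $C\gamma$. For the site $z_i$ it is at least
$c\gamma$. Therefore
\begin{equation}\label{mass}
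c\gamma N^{-1/(4d)}\le\|\nu_i\|_1\le C\gamma\ell_0^d.
\end{equation}
We shall measure with precision $\theta=\gamma N^{-1/(4d)}J^{-d-1}$. Since
$N\gamma\ge cN^{2/d}J^{2-2d}$, we have $\theta\ge1/N$.

By the Markov property, the number of near blocks in a tour has second moment
at most $C\gamma\ell_0^{2d}\log N$. By Chebyshev's inequality, their
contribution to $Y_{i,s}$ differs from $y_{i,s}$ by more than $\theta$ with
probability at most
\[
\frac{C\gamma\ell_0^{2d}\log N}{N\theta^2}
\le C(\log N)^{2d+1}N^{1/(2d)-2/d}J^{4d}\le C(\log N)^{2d+1}N^{-1/d}.
\]
A block which is not near does not touch the $i$-th address in its first
$\ell_0$ steps. That address is uniform, so the block spells it with
probability $q^{-k_0}$. The contribution of these blocks thus has mean
absolute value at most $CR^2N^{-4}\le C\theta/N$. Altogether
\[
\Prob^*(|Y_{i,s}-y_{i,s}|>2\theta)\le N^{-1/(2d)}.
\]
Call cell $i$ \emph{wrong} if $|Y_{i,s}-y_{i,s}|>2\theta$ for some $s$. From
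now on we fix addresses for which the expected number of wrong cells is at
most $KN^{1-1/(2d)}$. Put $N'=\lfloor N^{1-1/(4d)}\rfloor$.

The \emph{signature} of the $N$ tours is the array
$\tau=(\lfloor Y_{i,s}/\theta\rfloor)_{i,s}$. Each entry has at most $N^4$
possible values. Let $\mathcal L(\xi)$ be the set of possible signatures such
that, for all but at most $N'$ cells $i$,
\begin{equation}\label{fit}
|\theta\tau_{i,s}-y_{i,s}|\le3\theta\qquad\text{for all }s.
\end{equation}
Then $|\mathcal L(\xi)|\le2^N7^{KN}N^{4KN'}\le N^N$. By Markov's inequality,
with $\Prob^*$-probability $1-o(1)$ the scenery satisfies
\begin{equation}\label{list}
\Prob^*(\text{the signature of the tours lies in }\mathcal L(\xi)\mid\xi)\ge1/2.
\end{equation}

\emph{Step 4: no signature fits many sceneries.} We use the
Littlewood--Offord inequality \cite{Erd,Rog} in the following form. If $k$
coefficients all exceed the length of an interval, the corresponding linear
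combination of $k$ distinct free variables $\zeta(x)$ lies in that interval
with probability at most $Ck^{-1/2}$.

Fix $\tau$ and $i$, and consider the shells
\[
\Sigma_s=\{x:\sqrt{j_s}\le|x-z_i|\le2\sqrt{j_s}\},\qquad1\le s\le K.
\]
They are disjoint, consist of free sites of the cell, and avoid
$B(z_i,3\ell_0)$. Condition on the scenery outside the shells, which fixes
$\nu_i$. The measure $\nu_iP^{j_s}$ gives the later shells
$\Sigma_{s+1},\ldots,\Sigma_K$ total mass at most
$C\|\nu_i\|_1\exp(-cJ^{1/K})\le\theta$. By \eqref{mass}, it gives each site of
$\Sigma_s$ with the parity of $j_s$ mass at least
$c\|\nu_i\|_1J^{-d}\ge9\theta$. There are at least $cJ^{d/2}$ such sites.

Reveal the shells in increasing order. Given the earlier shells, the $s$-th
condition in \eqref{fit} confines the contribution of $\Sigma_s$ to
$y_{i,s}$ to a known interval of length $8\theta$. So \eqref{fit} has
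probability at most $(CJ^{-d/4})^K$. The cells are independent, and hence
\begin{equation}\label{anti}
\Prob^*(\tau\in\mathcal L(\xi))\le2^N(CJ^{-d/4})^{K(N-N')}\le N^{-KN/(40d)}.
\end{equation}

\emph{Step 5: the labels.} Put $\ell=3N^5$ and
$t_0=\lfloor N^{1+1/(2d)}\rfloor$. In a word of length $\ell+1$, treat the
stretches of $R^2$ steps which begin at the times $2kN^4$, $1\le k\le N$, as
$N$ tours, and compute their signature. Let $A(\tau)$ be the set of words
with signature $\tau$. If $\varepsilon=0$, we require in addition that the
word begin with $1,1$ followed by $t_0$ zeros. The labels are those sets
$A(\tau)$ for which
\begin{equation}\label{rare}
\bar Q(A(\tau))\le N^{-KN/(80d)}.
\end{equation}
The sets $A(\tau)$ are disjoint, so \eqref{anti} gives
$\E^*\sum_{\tau\in\mathcal L(\xi)}\bar Q(A(\tau))\le N^{-KN/(40d)}$. Thus,
with $\Prob^*$-probability $1-o(1)$, $A(\tau)$ is a label for every
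$\tau\in\mathcal L(\xi)$.

A walk from the origin steps to $e_1$ and $2e_1$, and then stays in $B(o,r)$
for $t_0$ steps, with probability at least $\exp(-Cr-Ct_0/r^2)\ge e^{-N}$.
After this, or after a tour, it is in $B(N^2)$. From any such position, it is
back at the origin when the next stretch begins with probability at least
$cN^{-2d}$. So \eqref{list} implies
\[
\sum_{\tau\in\mathcal L(\xi)}Q_0(A(\tau))\ge\tfrac12e^{-N}(cN^{-2d})^N.
\]
Since $|\mathcal L(\xi)|\le N^N$, we get $Q_0(A_0)\ge N^{-CN}$ with
$\Prob^*$-probability $1-o(1)$.

\emph{Step 6: the trap.} Let $\varepsilon=0$. With $\Prob^*$-probability
$1-o(1)$, every site of $B(3\ell)\setminus B(o,r)$ is within distance
$\log^2N$ of a site of color $1$. Indeed, such a site is either that close to
the sphere of ones, or has at least $c\log^4N$ free sites within that
distance.

Suppose that a walk from $y\in B(2\ell)\setminus\{0\}$ reads a label. At time
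$2$ it is outside $B(o,r)$, since the origin is the only neighbor of color
$1$ of the sphere of ones. It cannot cross that sphere while it reads zeros.
Outside $B(o,r)$, it meets the color $1$ within $\lceil\log^4N\rceil+1$ steps
with probability at least $c(\log N)^{-2d}$. Therefore, for every label $A$,
\begin{equation}\label{trap}
Q_y(A)\le\exp(-ct_0(\log N)^{-2d-4})\le\exp(-N^{1+1/(4d)}).
\end{equation}

We have found $C_1$, independent of $K$, with the following property. With
probability at least $N^{-C_1N}$, the original scenery satisfies
$Q_0(A_0)\ge N^{-C_1N}$ and, if $\varepsilon=0$, also \eqref{trap}. Take
$K=\lceil160dC_1M^2\rceil$, and let $N$ be the largest integer with
$N^{C_1N}\le n^{1/M}$. For large $n$ we have $N^{C_1N}\ge n^{1/(2M)}$. The
right sides of \eqref{rare} and \eqref{trap} are then at most $n^{-M}$, and
$\ell\le(\log n)^6$.
\end{proof}

\subsection{Second phase}
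From here to the end of this section we work under the assumptions of Theorem
\ref{thmC}. Let $\F_j$ be generated by $\xi$ and by everything concerning the
generations $0,\ldots,j$, including the spine in model (B). For
$s\le k\le k'$, let $\Pi_{k,k'}(s)$ be the number of pairs in
$G_k\times G_{k'}$ whose last common ancestor lies in $G_s$.

\begin{lemma}\label{tree}
Let $j\le s\le k\le k'$. In model (A),
\[
\E[Z_k\mid\F_j]=\frac{Z_j}{m_j}m_k,\qquad
\sum_{s'=s}^k\E[\Pi_{k,k'}(s')\mid\F_j]\le\frac{Z_j}{m_j}\,\frac{2m_km_{k'}}{m_s},
\]
and $Z_j/m_j$ converges a.s.\ and in $L^2$ to some $W>0$. In model (B),
\[
\E[Z_k\mid\F_j]=m_k+Z_j-m_j,\qquad
\E[\Pi_{k,k'}(s)\mid\F_j]\le C(k'+Z_j),
\]
and we put $W=1$. In both models $\E Z_kZ_{k'}\le Cm_km_{k'}$. The pairs whose
last common ancestor is earlier than generation $j$ have conditional expected
number at most $\E[Z_k\mid\F_j]\,\E[Z_{k'}\mid\F_j]$.
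\end{lemma}

\begin{proof}
In model (A), divide $\E[\Pi_{k,k'}(s')\mid\F_j]$ by $(Z_j/m_j)m_km_{k'}$. For
$s'<k$ the result is $2b_{s'}m_{s'}/m_{s'+1}^2\le2(1/m_{s'}-1/m_{s'+1})$, and
for $s'=k$ it is $1/m_k$. This gives the bound. The martingale $Z_j/m_j$
therefore has second moment at most $2$, so $\Prob(W>0)\ge1/2$. Applying this
to the descendants of one particle gives $\Prob(W>0\mid\F_j)\ge1/2$ for all
$j$. L\'evy's zero--one law shows that $W>0$ a.s.

In model (B), take $s<k$. A particle of $G_s$ outside the spine is the last
common ancestor of $\sigma^2$ pairs on average. The spine particle is the last
common ancestor of at most $Ck'$ pairs on average, by the third moment
assumption. For $s=k$ there are $Z_{k'}$ pairs. The last two statements follow
by taking $j=0$, and by the conditional independence of the subtrees rooted
in $G_j$.
\end{proof}

We use the scales $n_i=2^{3^i}$, for $i$ large. Fix $n=n_i$, with the labels
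and the length $\ell$ of Lemma \ref{beacon}. Give each particle $v\in G_k$
with $n<k\le2n$ the weight $\lambda(v)=1/(nm_k)$. The \emph{frequency} of a
label is the total weight of the particles whose last $\ell+1$ reports form a
word of that label. The \emph{dictionary} $\mathcal D_i$ is the union of the
$n^{d+1}$ most frequent labels, with ties broken by a fixed order. If there
are fewer labels, we take them all. The dictionary is observable, and it
depends on the scenery only through $B(2n)$.

A sequence of colors $\omega_0\omega_1\ldots$ has a \emph{match} at time $t$
if $\omega_t\ldots\omega_{t+\ell}\in\mathcal D_i$. It \emph{passes test $i$} if
it has at least $n^{3/4}$ matches at times $t\in(n,2n]$. This involves only
$\omega_1,\ldots,\omega_{3n}$.

\begin{lemma}\label{far}
For large $i$ and $|z|>5n_i$, we have
$\E\,Q_z(\text{test $i$ is passed})\le\exp(-n_i^{1/5})$.
\end{lemma}

\begin{proof}
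Put $n=n_i$ and $k=\lfloor n^{1/4}\rfloor$, and condition on $\mathcal D_i$.
The scenery in $B(z,3n)$ is still i.i.d. Call $y\in B(z,2n)$ \emph{bad} if
$Q_y(\mathcal D_i)>1/n$. This has probability at most $n^{d+2-M}$. If more
than $k(4\ell+1)^d$ sites are bad, then $k$ of them are at mutual distances
greater than $2\ell$. By independence, this has probability at most
$(Cn^{2d+2-M})^k\le2^{-k}$.

Otherwise, from any starting point, the expected time spent at bad sites in
$2n$ steps is at most an integer $\theta\le Ck\ell^d\log n$. By Markov's
inequality and the strong Markov property, that time exceeds $2k\theta$ with
probability at most $2^{-k}$.

Now consider the times in one residue class modulo $\ell+1$. At each of them,
given the earlier ones, a match starting at a site which is not bad has
probability at most $1/n$. So $k$ such matches occur in the class with
probability at most $\binom nkn^{-k}\le1/k!$. Outside all these events there
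are at most $2k\theta+k(\ell+1)<n^{3/4}$ matches.
\end{proof}

\begin{lemma}\label{near}
Let $X$ be an additional independent walk from the origin, with its own
errors. Almost surely, for all large $i$, its reports pass at least one of the
tests $i,\ldots,2i$.
\end{lemma}

\begin{proof}
Put $n=n_i$, $j=3n_{i-1}=3n^{1/3}$ and $\delta=1/(20d)$. Let $\Prob_i$ and
$\E_i$ denote conditioning on $\F_j$ and on the steps and errors of $X$ up to
time $j$. This information decides the tests before $i$. For each $c>0$, the
probability that the tests $i,\ldots,2i$ all fail, while each had conditional
probability at least $c$ of success, is at most $(1-c)^i$. So it suffices to
prove that a.s.
\[
\liminf_{i\to\infty}\Prob_i(X\text{ passes test }i)>0.
\]
In this proof constants may be random but do not depend on $i$, and all
estimates hold a.s.\ for large $i$.

\emph{The tree.} In model (B), the Borel--Cantelli lemma gives $Z_j\le n$. So
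in both models $\E_iZ_k\asymp m_k$ for $n<k\le2n$. We claim that, with $\dist$
the distance in the tree,
\begin{equation}\label{frost}
\E_i\sum_{v,v'}\lambda(v)\lambda(v')\one\{\dist(v,v')\le t\}\le C(t/n)^{d/2}
\qquad(t\ge n^\delta).
\end{equation}
For $t\ge n/2$ this holds because, by Lemma \ref{tree}, the sum over all pairs
has bounded mean. Let $t<n/2$. The generations of $v$ and $v'$ differ by at
most $t$, and their last common ancestor is at most $t$ generations back. By
Lemma \ref{tree}, the left side is at most $C(t/n)^2$ in model (B), which
suffices since $d\le4$. In model (A) it is at most $C(t/n)/m_{n/2}$. This
suffices for $d=2$. For $d\ge3$ use $m_{n/2}\ge n^{d/2-1-\delta/2}$ and
$t^{d/2-1}\ge n^{\delta/2}$. This is the only use of the growth condition.

\emph{The beacons.} Divide $[-\sqrt n,\sqrt n]^d$ into cubes with side of
order $n^\delta$. By Lemma \ref{beacon}, independence at distances greater
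than $6\ell$, and the Borel--Cantelli lemma, each cube contains an
$n$-beacon. So we can choose, as a function of $\xi$, a set $\mathcal X$ of
beacons in this box, at mutual distances at least $n^\delta$, with
$|\mathcal X|\asymp n^{d/2-d\delta}$. Put $q_x=Q_x(A_x)\ge n^{-\delta}$ for
$x\in\mathcal X$.

Let $I_v(x)$ indicate that the ancestor of $v$ which is $\ell$ generations
back is at $x$, and that the last $\ell+1$ reports of $v$ form a word of
$A_x$. Define
\[
\Phi_x=\frac1{q_x}\sum_v\lambda(v)I_v(x),\qquad
\Psi_x=\frac{\#\{t\in(n,2n]:X_t=x,\ X\text{ reads $A_x$ from time }t\}}{nq_x}.
\]
Under $\Prob_i$ the families $(\Phi_x)$ and $(\Psi_x)$ are independent. Since
$j=o(\sqrt n)$, we have $\E_i\Phi_x\asymp\E_i\Psi_x\asymp n^{-d/2}$.

\emph{Second moments.} Let $x\ne y$ be in $\mathcal X$ and $r=|x-y|$. Given the
tree as well, we claim that
\begin{equation}\label{two}
\Prob_i(I_v(x)=I_{v'}(y)=1)\le Cq_xq_y\,n^{-d/2}(\dist(v,v')+r^2)^{-d/2}.
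\end{equation}
The left side vanishes unless $\dist(v,v')\ge r-2\ell$, and then the last
$\ell+1$ particles of the two lines of descent are disjoint. Freeze the steps
and errors on these two segments. With probability $q_xq_y$ they would produce
words of $A_x$ and $A_y$ when started at $x$ and $y$.

The unfrozen steps after generation $j$ consist of $t_0$ common steps and two
arms of $t_1$ and $t_2$ steps, where $t_0+t_1$ and $t_0+t_2$ are at least
$n/2$. If $t_0<n/4$, both arms are long, and the required positions have
probability at most $Cn^{-d}$. If $t_0\ge n/4$, then
$t_1+t_2\ge\dist(v,v')-2\ell$, and the probability is at most
$Cn^{-d/2}p_{t_1+t_2}(x-y+e)$ for some $|e|\le4\ell$. By \eqref{heat} this
proves \eqref{two}, since $\dist(v,v')+r^2\le Cn$.

The same bound applies to two times of $X$. Summing it over dyadic ranges of
the distance, and using \eqref{frost} for $\Phi$, gives
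\[
\E_i\Phi_x\Phi_y\le Cn^{-d}\log\frac{Cn}{r^2},\qquad
\E_i\Psi_x\Psi_y\le Cn^{-d}\Big(\frac{\sqrt n}r\Big)^{d-2}\log\frac{Cn}{r^2}.
\]
For $x=y$ we discard the conditions on the reports. The same argument bounds
the probability of the two positions by
$C\ell^{d/2}n^{-d/2}(1+\dist(v,v'))^{-d/2}$. By \eqref{frost} and
$q_x\ge n^{-\delta}$ we obtain
\begin{equation}\label{diag}
\E_i\Phi_x^2\le n^{-d+(d+2)\delta},\qquad\E_i\Psi_x^2\le n^{-d/2-1+3\delta}.
\end{equation}

Let $Y=\sum_{x\in\mathcal X}\Phi_x\Psi_x$ and $\mu=|\mathcal X|n^{-d}$, so that
$\E_iY\asymp\mu$. At most $C(r/n^\delta)^d$ points of $\mathcal X$ lie within
distance $r$ of a given one. Hence the off-diagonal terms of $\E_iY^2$ add up
to at most $C\mu^2$. The diagonal terms add up to at most
$Cn^{-1+(2d+5)\delta}\mu^2$. By the Paley--Zygmund inequality,
$\Prob_i(Y\ge c\mu)\ge c$.

\emph{Counting the matches.} Let $\mathcal X^*$ be the set of
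$x\in\mathcal X$ with
\[
n^{-d/2-\delta}\le\Phi_x\le n^{-d/2+(d+3)\delta}.
\]
By \eqref{diag}, the terms of $Y$ outside $\mathcal X^*$ have total mean at
most $Cn^{-\delta}\mu$. The sum of all frequencies has bounded mean, so it is
at most $n$ with conditional probability $1-o(1)$. In that case every label of
frequency at least $n^{-d}$ is in the dictionary. This includes $A_x$ for
$x\in\mathcal X^*$, whose frequency is at least $q_x\Phi_x$. So with
conditional probability bounded below, the number of matches is at least
\[
\sum_{x\in\mathcal X^*}nq_x\Psi_x\ge n^{1-\delta}\,c\mu\,n^{d/2-(d+3)\delta}
\ge cn^{1-(2d+4)\delta}\ge n^{3/4}.\qedhere
\]
\end{proof}

Fix a large integer $i_0$. For $I\ge i_0$, let $E_I$ be the set of sequences
which, for every $i\in[i_0,I]$, pass at least one of the tests $i,\ldots,2i$.
Put $H_I(z)=Q_z(E_I)$, and let $H$ be the decreasing limit of $H_I$.

\begin{lemma}[The second phase works]\label{H}
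Almost surely $H(0)>0$ for all large $i_0$. For fixed $i_0$ and every $k$,
there is a constant $C_k$, independent of $I$, such that
\begin{equation}\label{tail}
\E H_I(z)\le C_k(1+|z|)^{-k}\qquad\text{whenever }|z|\le(3n_{2I+2})^{10}.
\end{equation}
In particular $H$ is a.s.\ rapidly decreasing.
\end{lemma}

\begin{proof}
By Lemma \ref{near} and Fubini's theorem, $H(0)\to1$ a.s.\ as
$i_0\to\infty$. For \eqref{tail} we may assume $|z|>5n_{2i_0}$. Let $i\le I$ be
maximal with $5n_{2i}<|z|$. Then $|z|\le(3n_{2i+2})^{10}$, and Lemma \ref{far}
gives $\E H_I(z)\le(i+1)\exp(-n_i^{1/5})$. Since
$\log_2n_{2i+2}=9(\log_2n_i)^2$, this proves \eqref{tail}. Letting
$I\to\infty$ shows that $\E\sum_z|z|^kH(z)<\infty$ for every $k$.
\end{proof}

\subsection{Third phase}
Let $\eta_n(y)$ be the number of particles of $G_n$ at $y$, and put
\[
a_n=\min(m_{\lfloor n/4\rfloor},n^{d/2-1}),\qquad g(t)=\sum_{n=1}^ta_nn^{-d/2}.
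\]
The sequence $(a_n)$ is nondecreasing, and $a_n\ge1$.

\begin{lemma}\label{L2}
We have $g(t)\to\infty$, and for every site $y$,
\[
\E\Big(\sum_{n=1}^t\frac{a_n}{m_n}\eta_n(y)\Big)^2\le Cg(t)^2.
\]
\end{lemma}

\begin{proof}
Each $n$ with $a_n=n^{d/2-1}$ gives $\sum_{k=n}^{2n}a_kk^{-d/2}\ge2^{-d/2}$. If
there are only finitely many such $n$, then $g$ diverges because
$\sum m_nn^{-d/2}$ does.

Two particles in generations $k\le k'$, with last common ancestor in $G_s$,
are both at $y$ with probability at most $Ck^{-d/2}(1+k'-s)^{-d/2}$. So it
suffices to show that for each $k\le t$,
\[
\sum_{k'=k}^ta_{k'}\sum_{s\le k}\frac{\E\Pi_{k,k'}(s)}{m_km_{k'}}(1+k'-s)^{-d/2}\le Cg(t).
\]
If $k'\ge2k$ or $s\le k/2$, then $k'-s\ge k'/2$. By Lemma \ref{tree}, these
terms contribute at most $Cg(t)$.

Consider the other terms. In model (A) we have
$a_{k'}\le m_{\lfloor k/2\rfloor}$ and
$\sum_{s>k/2}\E\Pi_{k,k'}(s)\le2m_km_{k'}/m_{\lfloor k/2\rfloor}$. So they
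contribute at most $2\sum_{r=1}^tr^{-d/2}\le2g(t)$. In model (B) we have
$a_n\asymp n^{d/2-1}$ and $g(t)\asymp\log(2t)$. They contribute at most
$Ck^{d/2-2}\sum_{r\le2k}(1+r)^{1-d/2}\le C\log(2k)$, since $d\le4$.
\end{proof}

Let $h(z)=H(z)$ for even $z$, and $h(z)=0$ for odd $z$.

\begin{lemma}[The third phase works]\label{avg}
For every fixed $i_0$ and every word $w=w_0\ldots w_k$, the sum
$\sum_zh(z)Q_z(w)$ is observable.
\end{lemma}

\begin{proof}
We consider only large $n$ with the parity of $k$. Let $I(n)$ be the largest
$I$ with $3n_{2I}\le n^{1/10}$, and put $j=j(n)=3n_{2I(n)}$. Call $v\in G_n$
\emph{selected} if its record ends with $w$, and if the record read backwards
from generation $n-k$ belongs to $E_{I(n)}$. Let $U_n(z)$ be the number of
selected particles whose ancestor in generation $n-k$ is at $z$. It vanishes
unless $z$ is even and $|z|\le n$. Put
\[
V_t(z)=\frac1{\bar g(t)}\sum_{n\le t}\frac{a_n}{m_n}U_n(z),\qquad
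\bar g(t)=\sum_{n\le t}a_n\bar p_n,
\]
where both sums run over the values of $n$ under consideration. Then
$\bar g(t)\asymp g(t)$ for large $t$, and $V_t=\sum_zV_t(z)$ is observable.

Condition on $\F_j$, which determines the dictionaries used in $E_{I(n)}$.
Take $v\in G_n$ whose ancestor in generation $j$ is at $x$, and a
nearest-neighbor path $z=x_0,x_1,\ldots,x_j$. The ancestors of $v$ in the
generations $n-k,\ldots,n-k-j$ occupy this path with probability
$(2d)^{-j}p_{n-k-2j}(x_j-x)$. Here $|x_j-x|\le|z|+2n^{1/10}$. Summing over
paths and particles gives
\begin{equation}\label{cond}
\frac{\E[U_n(z)\mid\F_j]}{m_n\bar p_n}=\rho_n(z)\,W_n\,H_{I(n)}(z)\,Q_z(w),
\qquad W_n=\frac{\E[Z_n\mid\F_j]}{m_n}.
\end{equation}
The factor $\rho_n(z)$ is bounded by a constant. For fixed even $z$ it tends
to $1$, uniformly on the probability space, by the local central limit
theorem. By Lemma \ref{tree}, $W_n\to W$ in $L^2$. So for fixed even $z$,
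\eqref{cond} converges to $Wh(z)Q_z(w)$ in $L^1$.

Since $j(n)\to\infty$ and $\bar g(t)\to\infty$, it follows that
\begin{equation}\label{weak}
\E[V_t(z)\phi]\to\E[Wh(z)Q_z(w)\phi]
\end{equation}
for every bounded $\phi$ which is measurable with respect to some $\F_{j_0}$.
We have $U_n(z)\le\sum_{|y-z|\le k}\eta_n(y)$, so $V_t(z)$ is bounded in $L^2$
by Lemma \ref{L2}. Hence \eqref{weak} extends to all bounded $\phi$.

Next, $n<(3n_{2I(n)+2})^{10}$. So \eqref{cond}, \eqref{tail} and the
Cauchy--Schwarz inequality give $\E V_t(z)\le C(1+|z|)^{-d-1}$, uniformly in
$t$. We may therefore sum \eqref{weak} over $z$. This shows that $V_t$
converges weakly in $L^1$ to $V=W\sum_zh(z)Q_z(w)$.

Passing to the limit in $\E[V_t\phi]=\E[V_t\,\E(\phi\mid\chi)]$ gives
$V=\E(V\mid\chi)$, so $V$ is observable. Finally, $W$ is positive and
observable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
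Put $\tilde D_c=(1-\varepsilon)D_c+(\varepsilon/\kappa)\mathrm{Id}$. Then
\[
Q_z(w)=(\tilde D_{w_0}P\tilde D_{w_1}\cdots P\tilde D_{w_k}\one)(z).
\]
Since $\sum_c\tilde D_c=\mathrm{Id}$ and $\varepsilon<1$, each $D_c$ is a fixed
linear combination of the $\tilde D_{c'}$. So every monomial is a fixed linear
combination of products of the above form. By Lemma \ref{avg},
$\langle h,T\one\rangle$ is observable for every monomial $T$. Taking adjoints,
so is $\langle\one,Th\rangle$.

The function $H_I$ is a finite linear combination of functions $T\one$, with
observable coefficients. Hence $\langle h,TH\rangle=\lim_I\langle h,TH_I\rangle$
is observable. If $T$ contains an even number of factors $P$, this equals
$\langle h,Th\rangle$. Otherwise $\langle h,Th\rangle=0$.

All this holds for each fixed large $i_0$. Now take the least such $i_0$ for
which the observable number $\langle\one,h\rangle$ is positive. It exists
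a.s.\ by Lemma \ref{H}.
\end{proof}

\section{The infinite scenery: Proof of Theorems \ref{thmA} and \ref{thmB}}
\label{s4}
\subsection{Fourth phase}
Theorem \ref{thmD} concerns the scenery alone. In this subsection we therefore
use the labels and beacons of Lemma \ref{beacon} for $\varepsilon=0$, and $n$
runs through the powers of $2$. Let $\mathcal B$ be the set of $n$-beacons in
$B(4n)$. Let $\alpha\ge n^{-1/M}$ be the probability that a given site is an
$n$-beacon. We work in complex $\ell^2(\Z^d)$, and put
$u_t=e^{\ii tP}\delta_0$ and
\[
\psi_z=\frac1{\alpha n}\sum_{t=1}^n\sum_{x\in\mathcal B}u_t(x-z)\,e^{-\ii tP}\delta_x.
\]

\begin{lemma}\label{typ}
Almost every scenery has the following properties.
\begin{itemize}
\item[(a)] For large $n$ and all $x\in\mathcal B$,
$\sum_{y\in B(4n^2)\setminus\{x\}}Q_y(A_x)\le n^{-90d}$.
\item[(b)] For large $n$, the differences of points of $\mathcal B$ generate
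$\Z^d$.
\item[(c)] For every $z$, $\|\psi_z-\delta_z\|_2\to0$ as $n\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The sites $y\in B(x,2\ell)$ contribute at most $(4\ell+1)^dn^{-M}$, by the
definition of a beacon. If $|y-x|>2\ell$, then $A_x$ is independent of the
scenery in $B(y,\ell)$, so $\E Q_y(A_x)\le n^{-M}$. The sum over all such
pairs with $x\in B(4n)$ and $y\in B(4n^2)$ has mean at most $Cn^{-97d}$. Apply
Markov's inequality and the Borel--Cantelli lemma.

(b) Let $v$ be $7\ell e_1$ or one of the vectors $7\ell e_1+e_k$. The sites $x$
and $x+v$ are both beacons with probability $\alpha^2$. The ball $B(4n)$
contains at least $\sqrt n$ independent pairs of this form. So $v$ fails to be
a difference with probability at most $\exp(-\alpha^2\sqrt n)$, which is
summable.

(c) Let $\beta$ be the indicator function of all the $n$-beacons in $\Z^d$,
and put
\[
\psi_z^*=\frac1{\alpha n}\sum_{t=1}^ne^{-\ii tP}\beta\,e^{\ii tP}\delta_z.
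\]
For $t\le n$, the operator $e^{\ii tP}$ is within $\sum_{k>3n}n^k/k!\le e^{-cn}$
of a polynomial in $P$ of degree $3n$. So
$\|\psi_z^*-\psi_z\|_2\le e^{-cn}/\alpha$ when $|z|\le n$. Moreover
$\E\psi_z^*=\delta_z$.

The value $u_t(x)$ is a product of $d$ integrals
$\frac1{2\pi}\int_{-\pi}^{\pi}e^{\ii(t/d)\cos\theta+\ii x_k\theta}\,d\theta$.
Van der Corput's lemma \cite[Chapter~VIII]{Stein} gives
$\|u_t\|_\infty\le C(1+|t|)^{-1/3}$. The covariance of $\beta(x)$ and
$\beta(y)$ is at most $\alpha$ in absolute value, and vanishes for
$|x-y|>6\ell$. Since $\|u_t\|_2=1$, we get
\[
\E\|\psi_z^*-\delta_z\|_2^2
\le\frac1{\alpha n^2}\sum_{t,t'=1}^n\|u_{t-t'}\|_\infty
\sum_{|x-y|\le6\ell}|u_t(x)||u_{t'}(y)|
\le\frac{C\ell^d}{\alpha n^{1/3}}.
\]
This is summable along the powers of $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
Let $\xi$ be as in Lemma \ref{typ}. Constants may now depend on $h$. Let
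$\mathcal K$ and $\mathcal K'$ be the closed linear spans of the vectors $Th$
and $T'h'$. Products and adjoints of monomials are monomials. So by
assumption, $Th\mapsto T'h'$ preserves inner products. It extends to a unitary
map $U:\mathcal K\to\mathcal K'$ with
\[
UD_c=D_c'U,\qquad UF(P)=F(P)U
\]
for every continuous function $F$ on $[-1,1]$. We show that $U$ comes from an
isometry of the lattice.

\emph{Step 1: beacons are sent to single sites.} Put
$h_n=(P^{n^2}+P^{n^2+1})h$. This function is at most $2\|h\|_1$ everywhere,
and at least $cn^{-d}$ on $B(5n)$. Its mass outside $B(3n^2)$ decays faster
than every power of $n$. For $x\in\mathcal B$ let
\[
f_x=\sum_{w\in A_x}D_{w_0}PD_{w_1}\cdots PD_{w_\ell}\,h_n .
\]
Then $f_x(x)\ge cn^{-d}Q_x(A_x)\ge cn^{-d-1}$. By Lemma \ref{typ}(a), the mass
of $f_x$ on $B(4n^2)\setminus\{x\}$ is at most $Cn^{-90d}$. Since
$f_x\le P^\ell h_n$, its mass outside $B(4n^2)$ is at most the mass of $h_n$
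outside $B(3n^2)$. Rescale $f_x$ so that $\|f_x\|_1=1$. For large $n$ we then
have $f_x(x)\ge1-\epsilon_n$, where $\epsilon_n=n^{-80d}$.

The vector $Uf_x$ is given by the same formula with $\xi'$ and $h'$, so it is
nonnegative. The two assumptions of the theorem give $\|Uf_x\|_1=1$ and
$\|Uf_x\|_2\ge1-\epsilon_n$. Since $\|f\|_2^2\le\|f\|_1\|f\|_\infty$, there is
a site $x'$ at which $Uf_x$ is at least $1-2\epsilon_n$. Thus
\begin{equation}\label{point}
\|f_x-\delta_x\|_2\le2\epsilon_n,\qquad\|Uf_x-\delta_{x'}\|_2\le4\epsilon_n.
\end{equation}

\emph{Step 2: the map $x\mapsto x'$ is rigid.} If $|F|\le1$ on $[-1,1]$, then
\eqref{point} gives, for $x,y\in\mathcal B$,
\begin{equation}\label{kernel}
|F(P)(x,y)-F(P)(x',y')|\le12\epsilon_n.
\end{equation}
For one of $k=n^2$ and $k=n^2+1$ we have $p_k(x-y)\ge cn^{-d}$. Hence
$p_k(x'-y')>0$, and so $|x'-y'|\le n^2+1$.

Now consider the kernel
\[
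k_t(v)=e^{t(P-1)}(0,v)=\frac1{(2\pi)^d}\int_{[-\pi,\pi]^d}\cos(\theta\cdot v)\,
e^{-(t/d)\sum_k(1-\cos\theta_k)}\,d\theta.
\]
Expanding $\cos(\theta\cdot v)$ and using symmetry, we find for $t\ge1$ that
\[
k_t(0)-k_t(v)=c_t\|v\|_2^2+O(|v|^4t^{-d/2-2}),\qquad c_t\asymp t^{-d/2-1}.
\]
With $t=n^9$, the bound \eqref{kernel} yields
\[
\big|\,\|x-y\|_2^2-\|x'-y'\|_2^2\,\big|\le C\epsilon_nt^{d/2+1}+Cn^8/t<1
\]
for large $n$. Both squared distances are integers, so they are equal.

Hence $x\mapsto x'$ is the restriction of a Euclidean isometry $\varphi_n$. By
Lemma \ref{typ}(b), its linear part maps $\Z^d$ into $\Z^d$. So $\varphi_n$ is
an isometry of the lattice, and composition with it commutes with $P$.

\emph{Step 3: focusing.} Fix $z$. By its definition,
$\psi_z=\sum_{x\in\mathcal B}F_x(P)\delta_x$ for continuous functions $F_x$ with
$|F_x|\le1/\alpha\le n$. Put
$\tilde\psi_z=\sum_{x\in\mathcal B}F_x(P)f_x\in\mathcal K$. By \eqref{point} and
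Step 2,
\[
\|\tilde\psi_z-\psi_z\|_2+\|U\tilde\psi_z-\psi_z\circ\varphi_n^{-1}\|_2
\le Cn^{d+1}\epsilon_n\to0.
\]
Lemma \ref{typ}(c) now shows that $\delta_z\in\mathcal K$ and that
$\|U\delta_z-\delta_{\varphi_n(z)}\|_2\to0$. So $\varphi_n(z)$ is eventually
constant. Taking $z=0,e_1,\ldots,e_d$, we see that $\varphi_n$ is eventually
equal to a fixed isometry $\varphi$. Then $U\delta_z=\delta_{\varphi(z)}$ for
all $z$, and $UD_c=D_c'U$ says that $\xi'(\varphi(z))=\xi(z)$.
\end{proof}

\subsection{End of the proof}
\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB}]
Assume first that we are in the setting of Theorem \ref{thmC}. Given $\chi$,
take two independent samples $(\xi,h)$ and $(\xi',h')$ from the conditional law
of $(\xi,h)$. By Theorem \ref{thmC}, they a.s.\ give the same values to
$\langle\one,Th\rangle$ and $\langle h,Th\rangle$ for all monomials. By Theorem
\ref{thmD}, $\xi\sim\xi'$ a.s.

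So the conditional law of $\xi$ given $\chi$ is a.s.\ carried by a single
equivalence class, which is countable. Let $\Lambda(\chi)$ be its
lexicographically first atom of maximal mass. This map is measurable, and
$\Lambda(\chi)\sim\xi$ a.s.

Assume now that $\sum m_nn^{-d/2}<\infty$. In model (B) this means $d\ge5$. The
expected number of visits to $x$ is $\sum_nm_np_n(x)$. By \eqref{heat} and
dominated convergence, it tends to $0$ as $|x|\to\infty$. Applying the
Borel--Cantelli lemma to a sufficiently sparse sequence of sites, we see that
a.s.\ infinitely many sites are never visited.

Condition on the branching random walk, the errors, and the colors of the
visited sites. This determines $\chi$, while the colors of the unvisited sites
remain i.i.d. The conditional law of $\xi$ therefore has no atoms, and gives
probability $0$ to the countable class of $\Lambda(\chi)$.
\end{proof}

\begin{thebibliography}{99}
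\bibitem{BC} \textsc{Benjamini, I.} and \textsc{Curien, N.} (2012) Recurrence
of the $\Z^d$-valued infinite snake via unimodularity. \emph{Electron. Commun.
Probab.} \textbf{17}. arXiv:1107.1226.
\bibitem{BK} \textsc{Benjamini, I.} and \textsc{Kesten, H.} (1996)
Distinguishing sceneries by observing the scenery along a random walk path.
\emph{J. Anal. Math.} \textbf{69}, 97--135.
\bibitem{dHS} \textsc{den Hollander, F.} and \textsc{Steif, J.E.} (2006) Random
walk in random scenery: a survey of some recent results. \emph{IMS Lecture
Notes Monogr. Ser.} \textbf{48}, 53--65.
\bibitem{Erd} \textsc{Erd\H os, P.} (1945) On a lemma of Littlewood and Offord.
\emph{Bull. Amer. Math. Soc.} \textbf{51}, 898--902.
\bibitem{Fink} \textsc{Fink, M.} (1997) Time reversed acoustics. \emph{Physics
Today} \textbf{50} (3), 34--40.
\bibitem{Kal} \textsc{Kalikow, S.A.} (1982) $T,T^{-1}$ transformation is not
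loosely Bernoulli. \emph{Ann. of Math.} \textbf{115}, 393--409.
\bibitem{Kes} \textsc{Kesten, H.} (1986) Subdiffusive behavior of random walk
on a random cluster. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}
\textbf{22}, 425--487.
\bibitem{LL} \textsc{Lawler, G.F.} and \textsc{Limic, V.} (2010) \emph{Random
Walk: A Modern Introduction.} Cambridge University Press.
\bibitem{LGL} \textsc{Le Gall, J.-F.} and \textsc{Lin, S.} (2016) The range of
tree-indexed random walk. \emph{J. Inst. Math. Jussieu} \textbf{15}, 271--317.
\bibitem{LeM} \textsc{Lember, J.} and \textsc{Matzinger, H.} (2008) Information
recovery from a randomly mixed up message-text. \emph{Electron. J. Probab.}
\textbf{13}, 396--466.
\bibitem{Lind} \textsc{Lindenstrauss, E.} (1999) Indistinguishable sceneries.
\emph{Random Structures Algorithms} \textbf{14}, 71--86.
\bibitem{LM} \textsc{L\"owe, M.} and \textsc{Matzinger, H.} (2002) Scenery
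reconstruction in two dimensions with many colors. \emph{Ann. Appl. Probab.}
\textbf{12}, 1322--1347.
\bibitem{M} \textsc{Matzinger, H.} (2005) Reconstructing a two-color scenery by
observing it along a simple random walk path. \emph{Ann. Appl. Probab.}
\textbf{15}, 778--819.
\bibitem{MPP} \textsc{Matzinger, H., Pachon, A.} and \textsc{Popov, S.} (2017)
Reconstruction of a multidimensional scenery with a branching random walk.
\emph{Ann. Appl. Probab.} \textbf{27}, 651--685.
\bibitem{MR} \textsc{Matzinger, H.} and \textsc{Rolles, S.W.W.} (2003)
Reconstructing a random scenery observed with random errors along a random
walk path. \emph{Probab. Theory Related Fields} \textbf{125}, 539--577.
\bibitem{Ng} \textsc{Nguyen, T.-M.} (2026) Graph reconstruction from the
colours observed along a random walk. arXiv:2612.09407.
\bibitem{PZ} \textsc{Peres, Y.} and \textsc{Zhai, A.} (2017) Average-case
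reconstruction for the deletion channel: subpolynomially many traces suffice.
\emph{Proc. 58th IEEE FOCS}, 228--239.
\bibitem{PP} \textsc{Popov, S.} and \textsc{Pachon, A.} (2011) Scenery
reconstruction with branching random walk. \emph{Stochastics} \textbf{83},
107--116.
\bibitem{Rog} \textsc{Rogozin, B.A.} (1961) An estimate for concentration
functions. \emph{Theory Probab. Appl.} \textbf{6}, 94--97.
\bibitem{Stein} \textsc{Stein, E.M.} (1993) \emph{Harmonic Analysis.} Princeton
University Press.
\end{thebibliography}
\end{document}
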